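# Compressing Distances in the Nuclear Norm

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that for every $\varepsilon>0$, any $n$ matrices, of any size and with aspect ratio at most $2^{\mathrm{poly}(n)}$, can be given labels of $O(n^\varepsilon)$ bits such that the labels of two matrices determine their nuclear-norm distance up to a factor $2+\varepsilon$. By comparison, dimension reduction in the nuclear norm is known to require dimension $n^{\Omega(1)}$ at every constant distortion, and general metrics require labels of $n^{\Omega(1)}$ bits. Some loss is unavoidable: below distortion $\sqrt2$, linearly many bits per point are needed.

For every Schatten-$p$ norm with $p<\infty$ we obtain distortion $3+\varepsilon$, and for $p=4$ we locate the transition exactly, at $2^{1/4}$. For $p=\infty$ we show that some $n$-point metrics embed with distortion below $2$ only into matrices of size $\Omega(n)$, which answers a question of Regev and Vidick.

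## 1 Introduction

The Johnson–Lindenstrauss lemma [JL84] maps any $n$ points of $\ell_2$ into dimension $O(\varepsilon^{-2}\log n)$ with distortion $1+\varepsilon$. One of its main uses is compression: each point is replaced by a short string from which distances can be read.

A *labeling with distortion $D$* assigns a bit string to each point of an $n$-point metric space. A fixed decoder, which sees the strings of $x\ne y$ and nothing else about the space, must output a number between $d(x,y)$ and $D\,d(x,y)$. Throughout, distances are scaled to lie in $[1,\Phi]$, with $\Phi\ge4$.

Compression can survive where dimension reduction fails. Brinkman and Charikar [BC05] showed that $\ell_1$ requires dimension $n^{\Omega(1/D^2)}$ at distortion $D$. Nevertheless, $\ell_1$ has labels of $O(\varepsilon^{-2}\log n\log\Phi)$ bits with distortion $1+\varepsilon$ [KOR00], and Indyk and Wagner [IW22] determined the optimal total size.

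General metrics behave differently. They need $\Omega(n^2)$ bits in total below distortion $3$. At a larger constant distortion $D$, the optimal label size is $n^{\Theta(1/D)}$ [Mat96, TZ05].

Let $\mathsf S_p$ be the Schatten class with norm $\|A\|_p=(\operatorname{Tr}|A|^p)^{1/p}$, and let $\mathsf S_p^d$ be its $d\times d$ version. For the nuclear norm, $p=1$, the standard routes to compression are blocked.

- Naor, Pisier and Schechtman [NPS18] proved that embedding $n$ points of $\mathsf S_1$ into a subspace of $\mathsf S_1$ with distortion $D$ can require dimension $n^{\Omega(1/D^2)}$.
- Regev and Vidick [RV19] proved that embedding into $\mathsf S_1^d$ with distortion $1+n^{-c}$ can require $d=2^{\Omega(n)}$. They pointed out that no upper bound was known, even for constant distortion.
- Andoni, Krauthgamer and Razenshteyn [AKR18] proved that data-independent sketches for $\mathsf S_1^d$ need $\Omega(\sqrt d/(D\log d))$ bits. See [Yan26] for linear sketches.

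Partition-based methods, such as [KP25] for $\ell_p$ and [ANNRW18] for near neighbor search in Schatten norms, pay for subpolynomial overhead with an unbounded distortion. To our knowledge, it was open whether any constant distortion allows the nuclear-norm distances of $n$ matrices to be stored in $n^{1+o(1)}$ bits. Our main theorem shows that every distortion above $2$ does.

**Theorem 1.** *For every $\varepsilon>0$ there is a $C$ such that any $n$ points of $\mathsf S_1$ have a labeling with distortion $2+\varepsilon$ and labels of at most $C(n^\varepsilon+\log^2n\,\log\log\Phi)$ bits.*

The bound does not involve the size of the matrices, and the decoder runs in time polynomial in the label length. In particular, it applies to the trace distances among any $n$ quantum states. The method extends to all finite $p$.

**Theorem 2.** *The same holds in $\mathsf S_p$ for every $1\le p<\infty$, with distortion $3+\varepsilon$ and $C=C(p,\varepsilon)$. In $\mathsf S_4$ it holds with distortion $2^{1/4}+\varepsilon$.*

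Unlike in $\ell_1$, distortion $1+\varepsilon$ is impossible, even if the decoder may read all the labels.

**Theorem 3.** *Let $1\le p<\infty$. Suppose that $D<2^{|1/2-1/p|}$, or that $D<3-C\log(2p)/p$, where $C$ is a universal constant. Then encoding all distances among $n$ points of $\mathsf S_p$ with distortion $D$ requires $\Omega(n^2)$ bits, even when $\Phi$ is bounded in terms of $p$.*

So for $p=4$ the total size drops from $\Theta(n^2)$ to $n^{1+o(1)}$ exactly at $2^{1/4}$. The constant $3$ is the best one valid for all $p$. For the nuclear norm, almost linear size becomes possible somewhere in $[\sqrt2,2]$; we do not determine where.

Every $n$-point metric embeds isometrically into $\mathsf S_\infty^{n-1}$ using diagonal matrices, so Theorem 2 fails for $p=\infty$. Regev and Vidick asked whether the size $n-1$ can be improved. Counting parameters leaves room for size $O(\sqrt n)$. We show that at most a constant factor can be gained.

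**Theorem 4.** *For every $1\le D<2$ there is a $c>0$ such that for every $n$, some $3n$-point metric space embeds into $\mathsf S_\infty^d$ with distortion $D$ only if $d\ge cn$.*

**Proof overview.** The main task is to certify, from two labels, that two points are close. Consider the graph of pairs at distance at most $1$. We give each point $y$ a *center* $z(y)$, computed from its neighbors, and certify closeness through $\|x-z(y)\|+\|z(y)-y\|$. The second term can be stored with $y$. The point of the proof is that the first term is far more compressible than $\|x-y\|$.

We first reduce to operators of bounded norm and bounded normalized rank (Section 3). On such operators, the norm is approximated by the trace of a polynomial of constant degree. The reduction cuts the spectrum at randomly shifted thresholds, in the spirit of Connes' trick as used in [RV19].

Next we cover the graph by pieces on which averaging over neighbors is hypercontractive, and hence has rapidly decaying singular values (Section 4). Decompositions into pieces of low threshold rank are due to Arora, Barak and Steurer [ABS15] (see also [HST20, Appendix B]), and the connection with hypercontractivity is developed in [BBH+12]. We prove a self-contained version.

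Any bounded expression built from sums, products and averages over neighbors is then close to a function of low rank (Section 5). Low-rank approximation does not preserve the operator norm, so the factors of a product are approximated one at a time, each much more accurately than the last.

Taking $z(y)$ to be the mean of the neighbors gives distortion $3$. Naor and Oleszkiewicz [NO19] showed that $3$ is the optimal constant in the corresponding barycentric inequality for general Banach spaces, and that $2$ is optimal for $L_1$. To reach $2$ in $\mathsf S_1$, we construct a better center by a polynomial iteration (Section 6).

**Open questions.** Is $\sqrt2$ the true threshold for the nuclear norm? Can the labels have polylogarithmic length at some constant distortion? Our constants are very large, and we do not give an efficient algorithm for constructing the labels. Our results also give no bound on the matrix size needed for embeddings into $\mathsf S_1^d$.

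## 2 Preliminaries

Fix $1\le p<\infty$ and $0<\varepsilon<1/10$. A *constant* may depend on $p$ and $\varepsilon$, except that $O(\varepsilon)$ hides a universal factor. Put $D_1=2$, $D_4=2^{1/4}$, and $D_p=3$ otherwise. We prove Theorems 1 and 2 with distortion $D_p+O(\varepsilon)$, which suffices after rescaling $\varepsilon$. We assume that $n$ exceeds a large constant, since otherwise each point can store all its distances, rounded.

Finitely many points of $\mathsf S_p$ can be approximated by matrices, and the map $A\mapsto2^{-1/p}\left(\begin{smallmatrix}0&A\\A^*&0\end{smallmatrix}\right)$ is isometric. So we assume that the points are Hermitian matrices.

We also use finite direct sums $\mathcal A$ of matrix algebras, with a weighted trace $\tau(\bigoplus Z_j)=\sum_jw_j\operatorname{Tr}Z_j$, where $w_j>0$. On $\mathcal A$ we write $\|Z\|_p=\tau(|Z|^p)^{1/p}$, $\operatorname{Re}Z=(Z+Z^*)/2$, and $\operatorname{rk}(\bigoplus Z_j)=\sum_jw_j\operatorname{rank}Z_j$. An element $Z$ is *$V$-flat* if it is Hermitian, $\|Z\|_\infty\le1$, and $\operatorname{rk}Z\le V$. Such an element has $\|Z\|_1\le V$ and $\|Z\|_2\le\sqrt V$.

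We use three standard facts.

- If $\varphi$ is convex on an interval, then $Z\mapsto\tau\varphi(Z)$ is convex on Hermitian elements with spectrum in that interval [Car10].
- If $\varphi$ is a polynomial, then the derivative of this map in direction $H$ is $\tau(\varphi'(Z)H)$.
- For any $N$ vectors in a real Hilbert space and $0<\eta<1$, some linear map into $\mathbb R^{O(\eta^{-2}\log N)}$ changes each inner product $\langle u,v\rangle$ among them by at most $\eta\|u\|\|v\|$. This is the inner-product form of [JL84].

## 3 Flattening the spectrum

In this section we show that a bounded set can be replaced, up to a small additive error, by a set of flat elements.

**Lemma 5.** *For every $\Delta\ge1$ there is a $V=V(\Delta,p,\varepsilon)\ge1$ with the following property. Let $E$ be a finite collection of pairs of Hermitian matrices, each matrix having $\|A\|_p\le\Delta$. Then there are a set $U$ containing both members of at least half of the pairs, and a map $F$ from $U$ to the $V$-flat elements of some $(\mathcal A,\tau)$, such that*
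$$\big|\,\|F(A)-F(B)\|_p-\|A-B\|_p\,\big|\le\varepsilon\qquad\text{for all }A,B\in U.\tag{1}$$

*Proof.* Let $L$ and $w$ be large integers, to be chosen. For a shift $s\in\{0,\dots,w-1\}$ and $j\in\mathbb Z$, set $u_j=L^{-(s+jw+1)}$ and $\ell_j=L^{-(s+(j+1)w)}$. Then
$$u_j/\ell_j\le L^w,\qquad u_j\le L^{-h}\ell_{j-h}\quad(h\ge1).$$
Let $A_j$ be the spectral part of $A$ whose eigenvalues have absolute value in $(\ell_j,u_j]$.

Each positive number misses all these intervals for exactly one shift. Hence $\|A-\sum_jA_j\|_p^p$ is at most $\Delta^p/w$ on average over $s$. Let $U$ consist of the matrices with $\|A-\sum_jA_j\|_p\le\varepsilon/4$. If $w\ge4(4\Delta/\varepsilon)^p$, Markov's inequality gives a shift for which $U$ contains both members of half of the pairs.

Define $F(A)=\bigoplus_jA_j/u_j$, with weights $w_j=u_j^p$. Only finitely many $j$ are needed. Since $\operatorname{rank}A_j\le\|A_j\|_p^p/\ell_j^p$, the element $F(A)$ is $V$-flat for $V=(L^w\Delta)^p$.

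Fix $A,B\in U$ and put $Z_j=A_j-B_j$. Then $\|F(A)-F(B)\|_p=\|\bigoplus_jZ_j\|_p$, while $\|A-B\|_p$ is within $\varepsilon/2$ of $\|\sum_jZ_j\|_p$. It remains to compare the sum with the direct sum.

Let $P_j$ project onto the span of the ranges of $A_i$ and $B_i$ for $i\le j$, and let $Q_j=P_j-P_{j-1}$. With $m_j=\|A_j\|_p^p+\|B_j\|_p^p$, we have $\operatorname{rank}Q_j\le m_j/\ell_j^p$ and
$$Z_j=\sum_{a,b\ge0}Q_{j-a}Z_jQ_{j-b}.$$
For fixed $(a,b)$, the matrices $Q_{j-a}Z_jQ_{j-b}$ have mutually orthogonal ranges, and so do their adjoints. Their sum and their direct sum therefore have the same norm $N_{ab}$. If $h=\max(a,b)\ge1$, then
$$N_{ab}^p\le\sum_j(2u_j)^p\operatorname{rank}Q_{j-h}\le(2L^{-h})^p\sum_jm_j\le(4\Delta L^{-h})^p.$$
So both $\|\sum_jZ_j\|_p$ and $\|\bigoplus_jZ_j\|_p$ are within $4\Delta\sum_{h\ge1}(2h+1)L^{-h}$ of $N_{00}$. This error is at most $\varepsilon/4$ for large $L$. ∎

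## 4 Finding hypercontractive subgraphs

Let $X$ and $Y$ be disjoint sets of size at most $n$. Set
$$\alpha=\varepsilon/5,\qquad q=2-\alpha,\qquad q'=q/(q-1).$$
A distribution $\pi$ on $X\times Y$, with marginals $\pi_X$ and $\pi_Y$, is *hypercontractive* if
$$\mathbb E_\pi f(x)g(y)\le\|f\|_{L_q(\pi_X)}\|g\|_{L_q(\pi_Y)}\qquad\text{for all }f,g\ge0.$$
The next lemma says that every graph carries such a distribution, and that any set of substantial measure under it is locally a substantial part of the graph.

**Lemma 6.** *Every nonempty $E\subseteq X\times Y$ supports a hypercontractive distribution $\pi$ with the following property. If $E_0\subseteq E$ and $\pi(E_0)\ge\beta>0$, then there is a vertex set $S$ that contains at least one edge of $E_0$ and satisfies*
$$\#\{\text{edges of }E_0\text{ inside }S\}\ge\tfrac14\beta^2n^{-2\alpha}\cdot\#\{\text{edges of }E\text{ meeting }S\}.$$

*Proof.* Discard isolated vertices, and let $\mu$ be uniform on $E$. Choose $f_0,g_0\ge0$ of norm one in $L_q(\mu_X)$ and $L_q(\mu_Y)$ so as to maximize $\lambda=\mathbb E_\mu f_0g_0$. Constant functions show that $\lambda\ge1$. Define
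$$\pi(x,y)=\mu(x,y)f_0(x)g_0(y)/\lambda.$$
The equality case of Hölder's inequality gives $\mathbb E_\mu[g_0\mid x]=\lambda f_0(x)^{q-1}$. Thus $\pi_X=f_0^q\mu_X$, and likewise $\pi_Y=g_0^q\mu_Y$. By maximality,
$$\mathbb E_\pi fg=\lambda^{-1}\mathbb E_\mu(ff_0)(gg_0)\le\|ff_0\|_{L_q(\mu_X)}\|gg_0\|_{L_q(\mu_Y)},$$
so $\pi$ is hypercontractive.

Let $a=\min(f_0(x),g_0(y))$ and $b=\max(f_0(x),g_0(y))$. Then $b^q\le n^2$ and $\mathbb E_\mu b^q\le2$. Hölder's inequality gives
$$\beta^q\le(\mathbb E_\mu 1_{E_0}ab)^q\le(\mathbb E_\mu1_{E_0}a^q)(\mathbb E_\mu b^{q'})^{q-1}\le2n^{2\alpha}\,\mathbb E_\mu1_{E_0}a^q,$$
where the last step uses $(q'-q)(q-1)=q\alpha$.

For $\theta\ge0$, let $S_\theta=\{x:f_0(x)^q>\theta\}\cup\{y:g_0(y)^q>\theta\}$. The $\mu$-measure of the edges of $E_0$ inside $S_\theta$ integrates over $\theta$ to $\mathbb E_\mu1_{E_0}a^q\ge\beta^2n^{-2\alpha}/2$. The measure of the edges meeting $S_\theta$ integrates to at most $2$. Some $S_\theta$ therefore has the required property. ∎

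Fix a hypercontractive $\pi$, and let $X_\pi$ and $Y_\pi$ be the supports of its marginals. Define $T:L_2(\pi_X)\to L_2(\pi_Y)$ by $Tf(y)=\mathbb E_\pi[f(x)\mid y]$. Let $\sigma_1\ge\sigma_2\ge\cdots$ be its singular values, padded with zeros, and put
$$k=\lceil\alpha^{-1}\ln\ln n\rceil.$$

**Lemma 7.** *We have $\sum_i\sigma_i^{2k}\le e$.*

*Proof.* Write $\rho=1-\alpha$, so that $q'=q/\rho$. Hypercontractivity says that $T$ and $T^*$ are contractions from $L_q$ to $L_{q/\rho}$. For $s\ge q$, Jensen's inequality gives $|Tf|^{s/q}\le T(|f|^{s/q})$, and similarly for $T^*$. Hence both are also contractions from $L_s$ to $L_{s/\rho}$.

The alternating product $R=\cdots TT^*T$ of $k$ factors is thus a contraction from $L_2$ to $L_s$, where $s=2/\rho^k$. Let $\nu$ be the marginal on its target space. The functional $f\mapsto Rf(v)$ has norm at most $\nu(v)^{-1/s}$. Computing the Hilbert–Schmidt norm of $R$ and using concavity,
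$$\sum_i\sigma_i^{2k}\le\sum_v\nu(v)^{1-\rho^k}\le n^{\rho^k}\le e.\qquad∎$$

## 5 Approximating by functions of low rank

We keep $\pi$ as above and consider functions $G:X_\pi\times Y_\pi\to\mathcal A$. Write $N(Z)=\max(\|Z\|_\infty,\|Z\|_2)$, which is a submultiplicative norm on $\mathcal A$. Define
$$\overline G(y)=\mathbb E_\pi[G(x,y)\mid y],\qquad\operatorname{dist}(G,H)=\mathbb E_{y\sim\pi_Y}\max_{x\in X_\pi}\|G(x,y)-H(x,y)\|_2.$$
The maximum runs over all $x$, not only the neighbors of $y$. This is what will make our tests correct on pairs that are far apart.

For $K\ge2$, call $G$ *$K$-simple* if
$$G(x,y)=\sum_j\psi_j(y)G_j(x)$$
with at most $K$ terms, where $\psi_j$ is real, $|\psi_j|\le K$, and $N(G_j)\le K$. In that case $N(G)\le K^3$.

For $t\ge1$, call $G$ *$t$-tame* if $N(G)\le2^t$ everywhere and, for every $0<\delta\le1/2$, there is a $K$-simple $G'$ with
$$\operatorname{dist}(G,G')\le\delta,\qquad\log_2K\le k^t\log_2(1/\delta).$$
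A function of $x$ alone with $N(G)\le2^t$ is $t$-tame. We say *tame* when $t$ is a constant.

**Lemma 8.** *If $G$ and $H$ are $t$-tame and $|c|\le2^t$, then $cG$, $G^*$, $G+H$, $GH$ and $\overline G$ are $O(t)$-tame.*

*Proof.* The bounds on $N$ are immediate, as are the first three claims.

For the product, choose a $K_1$-simple $G'$ with $\operatorname{dist}(G,G')\le\delta/2^{t+1}$. Then choose a $K_2$-simple $H'$ with $\operatorname{dist}(H,H')\le\delta/(2K_1^3)$. The identity
$$GH-G'H'=(G-G')H+G'(H-H')$$
gives $\operatorname{dist}(GH,G'H')\le\delta$. The function $G'H'$ is $K_1K_2$-simple, and $\log(K_1K_2)\le k^{O(t)}\log(1/\delta)$.

For the average, choose a $K$-simple $G'=\sum_j\psi_jG_j$ with $\operatorname{dist}(G,G')\le\delta/2$. Then $\operatorname{dist}(\overline G,\overline{G'})\le\delta/2$, and $\overline{G'}=\sum_j\psi_j\,TG_j$.

Let $u_i$ and $v_i$ be real orthonormal singular functions, with $Tu_i=\sigma_iv_i$. Put $M_{ij}=\sigma_i\,\mathbb E[u_i(x)G_j(x)]$, so that $N(M_{ij})\le K$. Let $\eta=\delta/(4K^3)$ and $m=\lceil e\eta^{-2k}\rceil$. Lemma 7 gives $\sigma_{m+1}\le\eta$. (If $T$ has rank less than $m$, use all its singular functions.) By Parseval's identity,
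$$\mathbb E_y\Big\|TG_j(y)-\sum_{i\le m}v_i(y)M_{ij}\Big\|_2\le\eta K.$$

Let $Y_0$ be the set of $y$ with $|v_i(y)|\le\sqrt{m/\eta}$ for all $i\le m$. By Chebyshev's inequality, its complement has measure at most $\eta$. The function
$$G''(y)=1_{Y_0}(y)\sum_j\sum_{i\le m}\psi_j(y)v_i(y)M_{ij}$$
is $(Km/\eta)$-simple. Its distance from $\overline{G'}$ has a contribution of at most $\eta K^3$ from $Y_0$ and at most $\eta K^3$ from the complement, for a total of $\delta/2$. Finally, $\log(Km/\eta)=O(k\log(K/\delta))\le k^{O(t)}\log(1/\delta)$. ∎

Since $k=O(\log\log n)$, a tame function has $n^{o(1)}$-simple approximations at every constant accuracy. This lets us compute traces from short vectors.

**Lemma 9.** *Let $t\ge1$ and $0<\delta\le1/2$ be constants, and let $G$ be $t$-tame. Let $H$ be either $t$-tame, or an arbitrary function of $y$ alone with $\|H\|_2\le2^t$. Then there are a set $Y_0\subseteq Y_\pi$ of measure at least $1-\delta$ and real vectors $a_x,b_y$, whose dimension and entries are bounded by $n^{o(1)}$, such that*
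$$\big|\operatorname{Re}\tau\big(G(x,y)H(x,y)\big)-\langle a_x,b_y\rangle\big|\le\delta\qquad\text{for all }x\in X_\pi,\ y\in Y_0.$$

*Proof.* Take a $K$-simple $G'=\sum_j\psi_jG_j$ with $\operatorname{dist}(G,G')\le\delta^2/2^{t+2}$. In the first case, take a simple $H'=\sum_l\psi'_lH_l$ with $\operatorname{dist}(H,H')\le\delta^2/(4K^3)$. In the second case, take $H'=H$. By Cauchy–Schwarz,
$$\mathbb E_y\max_x|\tau(GH)-\tau(G'H')|\le\delta^2/2.$$
So the maximum is at most $\delta/2$ outside a set of measure $\delta$.

In the first case,
$$\operatorname{Re}\tau(G'H')=\sum_{j,l}\psi_j(y)\psi'_l(y)\operatorname{Re}\tau(G_j(x)H_l(x)),$$
which is an inner product of the required form.

In the second case, $\operatorname{Re}\tau(G'H)=\sum_j\psi_j(y)\langle G_j(x)^*,H(y)\rangle$, where we use the real inner product of $L_2(\tau)$. Apply a Johnson–Lindenstrauss map $\Pi$, with accuracy $\delta/(2^{t+1}K^3)$, to these at most $(K+1)n$ vectors. Then $a_x=(\Pi G_j(x)^*)_j$ and $b_y=(\psi_j(y)\Pi H(y))_j$ incur a further error of at most $\delta/2$. ∎

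## 6 Certifying closeness

We begin with the center used for the nuclear norm. It depends only on the distribution of $A$, yet it works for every $B$.

**Lemma 10.** *For every $V\ge1$ there are $\eta>0$, an integer $m$, and an even real polynomial $\varphi$ with $\varphi(0)=0$, all depending only on $V$ and $\varepsilon$, with the following property. Let $A$ be a finitely supported random $V$-flat element. Starting from $z_0=0$, define*
$$Z_i=A-z_i,\qquad u_i=\varphi'(Z_i),\qquad\bar u_i=\mathbb Eu_i,$$
$$z_{i+1}=z_i+\eta\operatorname{Re}\mathbb E\big[Z_i\big(1+(u_i-\bar u_i)\bar u_i\big)\big].\tag{2}$$
*Let $z=z_m$ and $\Psi(A',B)=\tau\varphi(A'-z)+\tau\varphi(z-B)$. Then for all $V$-flat $A'$ and $B$, we have $\Psi(A',B)\ge0$ and*
$$(1-\varepsilon)\|A'-B\|_1\le\Psi(A',B)+\varepsilon,\tag{3}$$
$$\mathbb E\,\Psi(A,B)\le2\,\mathbb E\|A-B\|_1+\varepsilon.\tag{4}$$

*Proof.* Put $\kappa=\varepsilon/(4V)$, $\Lambda=\ln(4V/\varepsilon)$ and $R=e^{2\Lambda}$. Choose $m$ so large that $\eta=\Lambda/m$ satisfies $\eta\le1$ and $4\eta R^2V/\kappa\le\varepsilon/2$.

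Let $\varphi_0(s)=\sqrt{s^2+\kappa^2}-\kappa$. Since $\varphi_0''>0$, Weierstrass' theorem gives an even polynomial $\varphi$ with $\varphi(0)=0$ and $(1-\varepsilon)\varphi_0''\le\varphi''\le\varphi_0''$ on $[-R,R]$. On this interval,
$$0\le\varphi''\le1/\kappa,\qquad|\varphi'|\le1,\qquad(1-\varepsilon)\varphi_0(s)\le\varphi(s)\le|s|,\qquad\varphi(s)\le s\varphi'(s).$$

Write $z_{i+1}=z_i+\eta h_i$. If $\|Z_i\|_\infty\le R$, then $\|u_i\|_\infty\le1$, and so $\|(1-\bar u_i^2)+u_i\bar u_i\|_\infty\le2$. Induction on $i\le m$ now gives
$$1+\|z_i\|_\infty\le(1+2\eta)^i\le R,\qquad\sqrt V+\|z_i\|_2\le(1+2\eta)^i\sqrt V.$$
Thus $\|h_i\|_2\le2R\sqrt V$, and all arguments of $\varphi$ have spectrum in $[-R,R]$. In particular, $\Psi\ge0$.

*Proof of (3).* For $|u|\le1$ we have $su+\kappa\sqrt{1-u^2}\le\sqrt{s^2+\kappa^2}$, and hence $su\le\varphi_0(s)+\kappa u^2$. Let $U$ be the sign of $A'-B$, with value $0$ on the kernel. Then $\|U\|_2^2\le2V$. Computing in an eigenbasis of a Hermitian $Z$ gives
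$$\tau(UZ)\le\tau\varphi_0(Z)+2\kappa V.$$
Adding this for $Z=A'-z$ and $Z=z-B$, and multiplying by $1-\varepsilon$, proves (3).

*Proof of (4).* Fix $B$. Let $f_i=\mathbb E\,\tau\varphi(A-z_i)+\tau\varphi(z_i-B)$ and $\mu=\mathbb E\|A-B\|_1$. Fix $i$, drop it from $Z_i,u_i,\bar u_i,h_i$, and set $v=\varphi'(z_i-B)$. Consider
$$W=u+v-\bar u+(u-\bar u)\bar u(v-\bar u)=\begin{pmatrix}1&u\end{pmatrix}\begin{pmatrix}\bar u^3-\bar u&1-\bar u^2\\1-\bar u^2&\bar u\end{pmatrix}\begin{pmatrix}1\\v\end{pmatrix}.$$
When $\bar u$ is replaced by a scalar $s\in[-1,1]$, the middle matrix has characteristic polynomial $\lambda^2-s^3\lambda-(1-s^2)$. This is nonnegative at $\lambda=\pm1$ and has its minimum between these points, so both eigenvalues lie in $[-1,1]$. By the spectral theorem, the middle matrix is a contraction. The outer factors have norm at most $\sqrt2$, so $\|W\|_\infty\le2$.

We also have $\mathbb EW=v$ and $W-u=(1+(u-\bar u)\bar u)(v-\bar u)$. Writing $A-B=Z+(z_i-B)$ and using cyclicity of the trace,
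$$2\mu\ge\operatorname{Re}\mathbb E\,\tau(W(A-B))=\mathbb E\,\tau(uZ)+\tau(v(z_i-B))+\tau((v-\bar u)h).$$
Since $s\varphi'(s)\ge\varphi(s)$, it follows that $\tau((v-\bar u)h)\le2\mu-f_i$.

The function $s^2/(2\kappa)-\varphi(s)$ is convex on $[-R,R]$. Therefore
$$f_{i+1}\le f_i+\eta\,\tau((v-\bar u)h)+\eta^2\|h\|_2^2/\kappa,$$
and so
$$f_{i+1}-2\mu\le(1-\eta)(f_i-2\mu)+4\eta^2R^2V/\kappa.$$
As $f_0\le2V$, we conclude that $f_m-2\mu\le2Ve^{-\Lambda}+4\eta R^2V/\kappa\le\varepsilon$. ∎

From now on, $X$ and $Y$ are disjoint copies of the given point set, and
$$E=\{(x,y)\in X\times Y:\|x-y\|_p\le1\}.$$
A *$D$-certificate* on $U\subseteq X\cup Y$ assigns integer vectors $a_x$ and $b_y$, of a common dimension, to the vertices of $U$. It *accepts* $(x,y)$ if $\langle a_x,b_y\rangle\le0$, and every accepted pair must satisfy $\|x-y\|_p\le D$. Its *length* is the largest number of bits in one of its vectors.

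**Proposition 11.** *Let $V\ge1$ be a constant, and let $F$ map $U\subseteq X\cup Y$ to $V$-flat elements so that (1) holds. Let $\pi$ be a hypercontractive distribution on the edges of $E$ inside $U$. Then some subset of $U$ has a $(D_p+O(\varepsilon))$-certificate of length $n^{o(1)}$ whose accepted pairs have $\pi$-measure at least $\varepsilon/6$.*

*Proof.* Put $r=1+\varepsilon$, so that $\|F(x)-F(y)\|_p\le r$ on the support of $\pi$. We will construct a function $\Psi$ on $X_\pi\times Y_\pi$ and a constant $\theta$ with three properties.

(a) $\Psi$ is a sum of at most four terms $\operatorname{Re}\tau(GH)$ as in Lemma 9, plus a function of $y$ bounded by a constant.

(b) $\pi(\Psi\le\theta)\ge\varepsilon/3$.

(c) For every $(x,y)\in X_\pi\times Y_\pi$, if $\Psi(x,y)\le\theta+2\varepsilon$, then $\|F(x)-F(y)\|_p\le D_p+O(\varepsilon)$.

These properties suffice. Apply Lemma 9 with $\delta=\varepsilon/24$ to each term in (a). Add one coordinate for the function of $y$ and the constant $-\theta-\varepsilon$. Then round all entries to a grid of mesh $n^{-o(1)}$. The resulting inner product is within $\varepsilon$ of $\Psi-\theta-\varepsilon$ on $X_\pi\times Y_0$, where $\pi_Y(Y_0)\ge1-\varepsilon/6$. After scaling to integers, (c) and (1) show that this is a certificate, and (b) bounds the measure it accepts.

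In each case below, we regard $F(x)$ as a tame function of $x$.

*The case $p=1$.* Let $z(y)$ be the center from Lemma 10 for the random element $A=F(x)$, where $x\sim\pi(\cdot\mid y)$. The iteration (2) uses a constant number of the operations in Lemma 8, because $\varphi'$ has no constant term. Hence $z$ and $Z=F(x)-z(y)$ are tame. Set
$$\Psi(x,y)=\tau\varphi(Z)+\tau\varphi(z(y)-F(y)),\qquad\theta=2+4\varepsilon.$$
Write $\varphi(s)=s\chi(s)$. The polynomial $\chi$ has no constant term, so $\chi(Z)$ is tame, and $\tau\varphi(Z)=\tau(Z\chi(Z))$ gives (a). By (4), $\mathbb E_\pi\Psi\le2+3\varepsilon$, and Markov's inequality gives (b). Property (c) follows from (3).

*The case $p=4$.* Let $z(y)=\mathbb E_\pi[F(x)\mid y]$, and put $a=F(x)-z(y)$ and $b=F(y)-z(y)$. Then $a$ is tame and $b$ depends only on $y$. Set
$$\Psi=\|a-b\|_4^4+\|ab-ba\|_2^2.$$
The alternating terms $\tau(abab)$ cancel, leaving
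$$\Psi=\tau(a^4)-4\tau(a^3b)+6\tau(a^2b^2)-4\tau(ab^3)+\tau(b^4),$$
which gives (a).

Condition on $y$. Then $\mathbb Ea=0$, so $\mathbb E(a-b)^2=\mathbb Ea^2+b^2$. Consequently,
$$\mathbb E\|ab-ba\|_2^2\le4\tau\big((\mathbb Ea^2)b^2\big)\le\tau\big((\mathbb Ea^2+b^2)^2\big)\le\mathbb E\|a-b\|_4^4.$$
Thus $\mathbb E_\pi\Psi\le2r^4$, and (b) holds with $\theta=2r^4(1+\varepsilon)$. Property (c) holds because $\Psi\ge\|F(x)-F(y)\|_4^4$.

*General $p$.* Again let $z(y)=\mathbb E_\pi[F(x)\mid y]$. Put $Z=(F(x)-z(y))/2$, which is tame and satisfies $\|Z\|_\infty\le1$ and $\|Z\|_2^2\le V$. Let $\kappa=\varepsilon(2V)^{-1/p}$, and let $\varphi(s)=\max(|s|-\kappa,0)^p$, a convex function.

Since $\varphi(s)/s^2$ is continuous, there is a real polynomial $P$ with $|\varphi(s)-s^2P(s)|\le\varepsilon s^2/V$ on $[-1,1]$. Set $\Psi=\tau(Z\cdot ZP(Z))$ and $\theta=r^p+\varepsilon$. Then (a) holds, and $|\Psi-\tau\varphi(Z)|\le\varepsilon$ everywhere.

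By convexity, $\|z(y)-F(y)\|_p\le r$ for all $y\in Y_\pi$. Hence $\|Z\|_p\le r$ on the support of $\pi$, which gives (b).

For (c), suppose that $\Psi\le\theta+2\varepsilon$, and let
$$Z'=\tfrac13(F(x)-F(y))=\tfrac23Z+\tfrac13(z(y)-F(y)).$$
Convexity gives $\tau\varphi(Z')\le r^p+4\varepsilon$. Since $\operatorname{rk}Z'\le2V$,
$$\|Z'\|_p\le(\tau\varphi(Z'))^{1/p}+\kappa(2V)^{1/p}\le r+5\varepsilon.\qquad∎$$

## 7 Assembling the labels

We first handle a single scale.

**Proposition 12.** *There are labels of $O(n^\varepsilon)$ bits, and a fixed test on pairs of labels, such that the test accepts whenever $\|x-y\|_p\le1$ and accepts only if $\|x-y\|_p\le D_p+O(\varepsilon)$.*

*Proof.* We use the following greedy principle twice. Suppose that in every nonempty subgraph of a graph we can select a vertex set $S$ and a nonempty set of edges inside $S$, whose number is at least $\gamma$ times the number of edges of the subgraph meeting $S$. Repeatedly selecting $S$ and deleting its vertices then produces disjoint vertex sets whose selected edges form at least a $\gamma$ fraction of the graph.

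Let $E'\subseteq E$ be nonempty. We first localize by ball growing, as in [AP90]. Put $\Delta=\lceil1/\alpha\rceil$. In any nonempty subgraph, let $B_i$ be the graph ball of radius $i$ around a fixed non-isolated vertex, and let $e_i$ count the edges meeting $B_i$. Since $1\le e_i\le n^2$, some $i<\Delta$ has $e_{i+1}\le n^{2\alpha}e_i$. Select $S=B_{i+1}$ and the edges meeting $B_i$.

The greedy principle gives disjoint clusters that contain an $n^{-2\alpha}$ fraction of $E'$. After a translation, all points of a given cluster have norm at most $\Delta$. Apply Lemma 5 in each cluster, retaining at least half of its edges.

Now take any nonempty subgraph of the edges retained in one cluster. Let $\pi$ be the distribution from Lemma 6, and apply Proposition 11. Let $E_0$ be the set of edges of the subgraph that the certificate accepts, and restrict the certificate to the set $S$ given by Lemma 6. The greedy principle applies with $\gamma=\Omega(n^{-2\alpha})$.

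Altogether, we obtain certificates on disjoint vertex sets that accept an $\Omega(n^{-4\alpha})$ fraction of $E'$. Remove the accepted edges and repeat. Starting from $E'=E$, no edges remain after $O(n^{4\alpha}\log n)$ rounds.

For each round and each of its two copies, a point records the name of the certificate containing that copy, if there is one, together with its vector. This takes $n^{4\alpha+o(1)}=O(n^\varepsilon)$ bits. The test accepts if, in some round, the $X$-copy of $x$ and the $Y$-copy of $y$ belong to the same certificate and are accepted by it. ∎

Storing such a label at every scale would cost a factor $O(\log\Phi)$. We avoid this with a standard clustering argument; compare [HM06, IW22].

*Proof of Theorems 1 and 2.* Let $\mathcal P_s$ be the partition into connected components of the graph that joins points at distance at most $s$. These partitions are nested. Order the points so that every class of every $\mathcal P_s$ is an interval.

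Let $r$ range over the powers of $1+\varepsilon$ in $[1,2\Phi]$. Call the classes of $\mathcal P_r$ *coarse* and those of $\mathcal P_{\varepsilon r/n}$ *fine*. A fine class has diameter at most $\varepsilon r$. In each coarse class, designate a largest fine class as *heavy*. Points outside the heavy classes are *light at $r$*.

If $x$ is light at $r$, its coarse class is at least twice as large as its fine class. This can happen at most $\log_2n$ times along a sequence of scales with consecutive ratios at least $n/\varepsilon$. The scales split into $O(\log n)$ such sequences, so each point is light at $O(\log^2n)$ scales.

The label of $x$ contains its position in the order. For each $r$ at which $x$ is light, it also contains:

- the exponent of $r$;
- the label from Proposition 12 for the point set scaled by $1/r$;
- the endpoints of the heavy class inside its coarse class, provided that $x$ is within distance $r$ of that class.

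Say that $r$ is *witnessed* for $x\ne y$ if both points are light at $r$ and the test accepts, or if one point lies in the interval that the other recorded at $r$. A witnessed scale satisfies $\|x-y\|_p\le D'r$, where $D'=D_p+O(\varepsilon)$ is fixed.

Let $r_0$ be the least scale with $r_0\ge\|x-y\|_p$. At this scale, $x$ and $y$ lie in the same coarse class and in different fine classes. So at least one of them is light, and $r_0$ is witnessed.

The decoder outputs $D'$ times the least witnessed scale, and its distortion is at most $(1+\varepsilon)D'$. The labels have $O(\log^2n\,(n^\varepsilon+\log\log\Phi))$ bits. Rescaling $\varepsilon$ completes the proof. ∎

## 8 Lower bounds

The first construction uses the familiar fact that every graph is the anticommutation graph of a family of Pauli operators. The factor $\sqrt2$ caused by anticommutation also appears in [BRS17, NO19, RV19].

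*Proof of Theorem 3.* We normalize the trace throughout, which only rescales distances. It suffices to encode $\Omega(n^2)$ bits in distances that take either a small or a large value, with ratio greater than $D$.

Given a graph on $\{1,\dots,n\}$, let $A_i$ act on $n$ qubits by the Pauli matrix $X$ on qubit $i$ and the Pauli matrix $Z$ on each neighbor $j<i$. If $i$ and $j$ are adjacent, then $A_i$ and $A_j$ anticommute, and $\|A_i-A_j\|_p=\sqrt2$. Otherwise they commute, and $A_iA_j$ is a traceless Hermitian unitary, so $\|A_i-A_j\|_p=2^{1-1/p}$. The ratio of these two values is $2^{|1/2-1/p|}$.

For the second range we may assume that $p\ge2$. Take a bipartite graph on $n$ vertices with balanced sides, and attach a register $\mathbb C^m$ to each vertex, where $m=\lceil p\rceil^2$. For a left vertex $x$, let $P_x$ project register $x$ onto its first basis vector. For a right vertex $y$, let $S_y$ cyclically shift register $y$ and the registers of all its neighbors. Let $Q_y=\frac1m\sum_{j=0}^{m-1}S_y^j$, which is a projection.

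Use the points $A_x=2P_x-1$ and $B_y=-2Q_y$, so that $A_x-B_y=2(P_x+Q_y)-1$.

- If $x$ and $y$ are not adjacent, the projections commute and their product has trace $m^{-2}$. Hence $\|A_x-B_y\|_p\ge3m^{-2/p}$.
- If they are adjacent, then $P_xQ_yP_x=P_x/m$. Hence $\|P_x+Q_y\|_\infty\le1+\|P_xQ_y\|_\infty=1+m^{-1/2}$, and $\|A_x-B_y\|_p\le1+2m^{-1/2}$.

The ratio is $3-O(\log(2p)/p)$. All distances lie between positive constants depending only on $p$. ∎

For the operator norm, we add points that force a single pair of vectors to read a whole column of a random sign matrix.

*Proof of Theorem 4.* Let $(s_{xy})$ be an $n\times n$ sign matrix. Form a bipartite graph with $n$ left vertices $x$ and $2n$ right vertices $y^+,y^-$. Join $x$ to $y^+$ if $s_{xy}=1$, and to $y^-$ otherwise. Use the graph metric truncated at $4$, so that $y^+$ and $y^-$ are at distance $4$.

Suppose that every such space embeds into $\mathsf S_\infty^d$ with distortion $D$. Normalize an embedding $f$ to be $1$-Lipschitz, and translate it so that all images have norm at most $4$. Choose unit vectors $u_y,v_y$ with
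$$\langle u_y,(f(y^+)-f(y^-))v_y\rangle\ge4/D.$$
Let $\theta_y=\frac12\operatorname{Re}\langle u_y,(f(y^+)+f(y^-))v_y\rangle\in[-4,4]$, and put $\gamma=2/D-1>0$. Each $x$ is at distance $1$ from its neighbor among $y^+$ and $y^-$, so
$$s_{xy}\big(\operatorname{Re}\langle u_y,f(x)v_y\rangle-\theta_y\big)\ge\gamma.$$
Summing over $x$ and $y$ gives
$$\gamma n^2\le4\sup_{u,v}\sum_x\Big\|\sum_ys_{xy}v_yu_y^*\Big\|_1+4\sum_y\Big|\sum_xs_{xy}\Big|,\tag{5}$$
where the supremum is over all choices of $2n$ unit vectors.

Now take the signs independent and uniform. The last sum in (5) has expectation at most $n^{3/2}$.

For fixed $u$ and $v$, the expression under the supremum has expectation at most $n\sqrt{dn}$, because $\|\cdot\|_1\le\sqrt d\,\|\cdot\|_2$. Changing one sign changes it by at most $2$. By the bounded differences inequality, it is subgaussian with variance proxy $n^2$.

Restricting each vector to a $\delta$-net of the unit sphere leaves at most $(3/\delta)^{4dn}$ choices and costs at most $2\delta n^2$. The expected supremum is therefore at most
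$$n\sqrt{dn}+n\sqrt{8dn\ln(3/\delta)}+2\delta n^2.$$
Taking $\delta=\gamma/16$ and averaging (5) gives $d=\Omega(\gamma^2n/\ln(48/\gamma))$. ∎
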